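# Alexandrov–Fenchel inequalities for non-convex capillary hypersurfaces in the half-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study capillary hypersurfaces in the half-space $\overline{\mathbb R}^{n+1}_+$ with contact angle $\theta\in(0,\pi/2]$, assuming neither convexity nor star-shapedness. If the hypersurface is $(k+1)$-convex, or more generally if its Newton tensors $T_1,\dots,T_k$ are nonnegative, we prove the sharp Alexandrov–Fenchel inequality between any two of the quermassintegrals $\mathcal V_{0,\theta},\dots,\mathcal V_{k+1,\theta}$, provided $n\ge 12(k+1)^2\log(k+1)$. The inequalities with the volume hold in every dimension. Equality holds only for spherical caps. The proof combines a Steiner formula relative to a convex potential, Perron's method for a Hessian quotient equation, and a root estimate for hyperbolic polynomials.

## 1. Introduction

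The Alexandrov–Fenchel inequalities say that, among convex bodies with one quermassintegral prescribed, balls minimize all the higher ones [16]. How much convexity they need is an old question. Trudinger [17] proposed an argument for $k$-convex domains, which was later found to be incomplete. Guan and Li [7] proved the inequalities for $k$-convex star-shaped domains by an inverse curvature flow.

Without star-shapedness, Chang and Wang [2] treated $(k+1)$-convex domains with non-sharp constants. The sharp comparison with the volume in that class is due to Chang–Wang [3] and Qiu [15]. Minkowski's inequality for mean convex surfaces in $\mathbb R^3$ was settled recently [5, 10], and Li and Li [9] proved the top inequality for $(n-1)$-convex spheres.

This paper concerns the capillary version of the question. Let $\Sigma\subset\overline{\mathbb R}^{n+1}_+$ be a smooth, compact, properly embedded hypersurface, not necessarily connected. Together with a compact region $D\subset\partial\mathbb R^{n+1}_+$ it bounds an open set $\Omega$. Let $\nu$ be the outer unit normal and $E=e_{n+1}$. We call $\Sigma$ *$\theta$-capillary* if $\langle\nu,E\rangle=\cos\theta$ on $\partial\Sigma$. The quermassintegrals of Wang, Weng and Xia [19] can be written as

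$$
\mathcal V_{0,\theta}=|\Omega|,\qquad 
\mathcal V_{j+1,\theta}=\frac1{n+1}\int_\Sigma H_j\,\big(1-\cos\theta\,\langle\nu,E\rangle\big)\,dA,\quad 0\le j\le n, \tag{1.1}
$$

where $H_j$ is the normalized $j$th mean curvature. Put $\mathbb B_\theta=\{y:|y|\le1,\ \langle y,E\rangle\ge\cos\theta\}$. The inequalities in question are

$$
\frac{\mathcal V_{j,\theta}}{|\mathbb B_\theta|}\ \ge\ \left(\frac{\mathcal V_{\ell,\theta}}{|\mathbb B_\theta|}\right)^{\frac{n+1-j}{n+1-\ell}},\qquad 0\le\ell<j\le n. \tag{1.2}
$$

For $(j,\ell)=(1,0)$ this is the relative isoperimetric inequality. It holds for every $\Omega$, with equality only for spherical caps [11, Chapter 19].

For convex $\Sigma$, (1.2) was conjectured in [19]. It was proved there for $j=n$ and $\theta\le\pi/2$, by Hu, Wei, Yang and Zhou [8] for all pairs when $\theta\le\pi/2$, and by Mei, Wang, Weng and Xia [14] for all angles. The case $(j,\ell)=(2,1)$ is also known for star-shaped mean convex hypersurfaces [20]. These proofs parametrize $\Sigma$ by its Gauss map or as a radial graph. Our aim is to assume only a pointwise curvature condition.

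Let $T_i=\partial\sigma_{i+1}/\partial h$ be the Newton tensors of the second fundamental form $h$. For $1\le k\le n-1$, we call $\Sigma$ **$k$-admissible** if $T_1,\dots,T_k$ are positive semidefinite everywhere. Then

$$
(k+1)\text{-convex}\ \Longrightarrow\ k\text{-admissible}\ \Longrightarrow\ k\text{-convex},
$$

where $k$-convex means $H_1,\dots,H_k\ge0$. For $k\le n-2$ the class contains hypersurfaces with handles, such as a thin arch with flared feet standing on the hyperplane.

**Theorem 1.1.** *Let $\theta\in(0,\frac\pi2]$ and $1\le k\le n-1$, and assume*

$$
n-k\ \ge\ (k+1)^2\Big(1+2\log\frac nk\Big). \tag{1.3}
$$

*Then every $k$-admissible $\theta$-capillary hypersurface $\Sigma\subset\overline{\mathbb R}^{n+1}_+$ satisfies (1.2) for all $0\le\ell<j\le k+1$. Equality holds for one such pair if and only if $\Sigma$ is a spherical cap.*

Condition (1.3) holds whenever $n\ge12(k+1)^2\log(k+1)$. So for each $k$ the theorem covers all but finitely many dimensions. No such condition is needed for the comparison with the volume.

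**Theorem 1.2.** *Let $\theta\in(0,\frac\pi2]$ and $1\le k\le n-1$. Every $k$-admissible $\theta$-capillary hypersurface satisfies (1.2) for $j=k+1$ and $\ell=0$, with equality if and only if it is a spherical cap.*

For $k=1$, Theorem 1.1 is a Minkowski inequality. Write $H=\sigma_1(h)$.

**Corollary 1.3.** *Let $n\ge33$ and $\theta\in(0,\frac\pi2]$. Let $\Sigma$ be $\theta$-capillary, and suppose that no principal curvature exceeds $H$. Then*

$$
\int_\Sigma H\,dA-\sin\theta\cos\theta\,|\partial\Sigma|\ \ge\ n\big((n+1)|\mathbb B_\theta|\big)^{\frac1n}\big(|\Sigma|-\cos\theta\,|D|\big)^{\frac{n-1}n},
$$

*with equality if and only if $\Sigma$ is a spherical cap.*

**Remark 1.** These results fall short of the full problem, which asks for (1.2) up to $j=k+1$ under $k$-convexity alone. We use the extra condition $T_k\ge0$, we do not treat obtuse angles, and we have not removed (1.3). The dimension condition is used only through Lemma 5.1.

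The proof compares $\Omega$ with a convex function $U$ whose gradient lies in $\mathbb B_\theta$. The use of such a potential goes back to Gromov's proof of the isoperimetric inequality, and it appears in [2, 3, 15] with $U$ a Brenier potential. Here $U$ is instead a subsolution of $\det D^2U=H_{k+1}(D^2U)$.

We first write each quermassintegral as a Hessian integral of $U$ plus explicit boundary terms. We then compare two consecutive orders term by term. The delicate terms are mixed discriminants of $h$ and $D^2U$, which we estimate by the barrier method of Marcus, Spielman and Srivastava [13]. Comparing a curvature quotient with a Gauss-type measure is also the strategy of Wei and Zhang [21] for convex bodies in hyperbolic space.

The paper is organized as follows. Section 2 collects preliminaries. Section 3 proves the Steiner formula, and Section 4 constructs the subsolution. Section 5 compares consecutive quermassintegrals. The two theorems are proved in Section 6.

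## 2. Preliminaries

From now on $\theta\in(0,\pi/2]$, $N=n+1$, $W=\mathbb B_\theta$ and $\mathcal V_j=\mathcal V_{j,\theta}$.

### 2.1. Capillary hypersurfaces and spherical caps

Let $\mu$ be the outer conormal of $\partial\Sigma$ in $\Sigma$. Along $\partial\Sigma$,

$$
E=\cos\theta\,\nu-\sin\theta\,\mu. \tag{2.1}
$$

In particular $\nu-\cos\theta\,E$ is horizontal there. For small $|z|$, the map $x\mapsto x+z(\nu-\cos\theta\,E)$ therefore takes $\Sigma$ to a $\theta$-capillary hypersurface $\Sigma_z$. It has the same normal, and its Weingarten map is $h(I+zh)^{-1}$. The normal speed of this family is $1-\cos\theta\langle\nu,E\rangle>0$, so the enclosed domain $\Omega_z$ has volume

$$
|\Omega_z|=|\Omega|+\int_0^z\!\!\int_\Sigma\big(1-\cos\theta\langle\nu,E\rangle\big)\det(I+sh)\,dA\,ds=\sum_{j=0}^{N}\binom Nj\mathcal V_j\,z^j. \tag{2.2}
$$

The functional $\mathcal V_j$ is homogeneous of degree $N-j$ under dilations. The spherical cap of radius $R$ bounds a horizontal translate of $R(W-\cos\theta\,E)$ and has $\mathcal V_j=|W|R^{N-j}$. Hence caps give equality in (1.2).

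Under a normal variation with speed $f$ supported in the interior of $\Sigma$, one has [19]

$$
\frac d{dt}\mathcal V_j=\frac{N-j}N\int_\Sigma fH_j\,dA,\qquad 0\le j\le n. \tag{2.3}
$$

### 2.2. Elementary symmetric polynomials

For a symmetric form $X$ on a Euclidean space of dimension $d$, let $\sigma_j(X)$ be the $j$th elementary symmetric function of its eigenvalues, with $\sigma_{-1}=0$. Put $H_j=\sigma_j/\binom dj$. The Gårding cone $\Gamma_j=\{\sigma_1,\dots,\sigma_j>0\}$ is convex, and its closure is $\overline\Gamma_j=\{\sigma_1,\dots,\sigma_j\ge0\}$. On $\Gamma_j$ we have Newton's inequalities

$$
\frac{H_j}{H_{j-1}}\le\frac{H_{j-1}}{H_{j-2}}\le\dots\le H_1 ,
$$

and equality in any of them forces $X$ to be a multiple of $I$.

Write $\partial_A$ for the derivative in the direction $A$. For a unit vector $v$,

$$
\partial_I\sigma_j=(d-j+1)\sigma_{j-1},\qquad \partial_{v\otimes v}\sigma_{j}(X)=\sigma_{j-1}(X|_{v^\perp}). \tag{2.4}
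$$

So restriction to a hyperplane maps $\overline\Gamma_j$ into $\overline\Gamma_{j-1}$. Moreover, $\Sigma$ is $k$-admissible exactly when $h|_{v^\perp}\in\overline\Gamma_k$ for every unit tangent vector $v$. Averaging over $v$ shows that then $h\in\overline\Gamma_k$. Admissibility is preserved when a positive semidefinite form is added to $h$.

### 2.3. Hyperbolic polynomials

Let $P$ be a homogeneous polynomial of degree $q\ge1$ on symmetric forms, with $P(I)>0$. It is *hyperbolic* if $s\mapsto P(X-sI)$ has only real roots $\lambda_1(X),\dots,\lambda_q(X)$ for every $X$. Let $\Gamma(P)$ be the set where all these roots are positive, and define on it

$$
R_P=\frac{P}{\partial_IP}=\Big(\sum_i\lambda_i^{-1}\Big)^{-1}.
$$

We use two published facts.

* (Gårding [6].) $\Gamma(P)$ is a convex cone. If $q\ge2$ and $A\in\Gamma(P)$, then $\partial_AP$ is hyperbolic, is positive on $\Gamma(P)$, and $\Gamma(P)\subset\Gamma(\partial_AP)$.
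* (Bauschke–Güler–Lewis–Sendov [1].) $R_P$ is concave on $\Gamma(P)$.

The polynomial $\sigma_j$ is hyperbolic with cone $\Gamma_j$. We write $R_j=R_{\sigma_j}=H_j/(jH_{j-1})$. Part (c) below is the barrier step of [13].

**Lemma 2.1.** *Let $X\in\Gamma(P)$.*

*(a) $R_P(X+A)\ge R_P(X)$ for $A\in\overline{\Gamma(P)}$, and $R_P(X+sI)\ge R_P(X)+s/q$ for $s\ge0$.*

*(b) If $q\ge2$ and $A\in\Gamma(P)$, then $R_{\partial_AP}(X)\ge R_P(X)$. Likewise $R_{j-1}(X|_{v^\perp})\ge R_j(X)$ for positive definite $X$ and $2\le j\le d$.*

*(c) If $q\ge2$ and $0<R\le R_P(X)$, then $X-RI\in\Gamma(P)$ and $R_{\partial_IP}(X-RI)\ge R$.*

*Proof.* The function $R_P$ is positive, concave and homogeneous of degree one, hence superadditive. Since $R_P(I)=1/q$, this gives (a).

By (a), $\partial_AR_P\ge0$ for $A\in\overline{\Gamma(P)}$. This says $\partial_AP\cdot\partial_IP\ge P\cdot\partial_I\partial_AP$, which is the first claim of (b). The second claim is the case $P=\sigma_j$, $A=v\otimes v$.

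For (c), note that $R_P(X)<\min_i\lambda_i(X)$ because $q\ge2$. So $g(s)=R_P(X-sI)$ is defined and concave on $[0,R]$. Differentiation gives $1+g'(s)=g(s)/R_{\partial_IP}(X-sI)$. Concavity gives $g(R)-Rg'(R)\ge g(0)\ge R$, that is, $g(R)\ge R(1+g'(R))$. These two relations prove (c). ∎

## 3. A Steiner formula relative to a potential

Let $U$ be smooth near $\overline\Omega$, and put $p=DU$ and $B=D^2U$. Assume that $p$ takes values in the interior of $W$.

Decompose $\overline\Omega$ into four strata $Z$: the open set $\Omega$, the interiors of $\Sigma$ and $D$, and $\partial\Sigma$. Their codimensions are $r=0,1,1,2$. An outer normal vector of $\overline\Omega$ at $x$ has the form

$$
\eta=\alpha\nu-\gamma E,\qquad\alpha,\gamma\ge0,
$$

with $\alpha=0$ if $x\notin\Sigma$ and $\gamma=0$ if $x\notin D$. Let $F_x$ be the set of those $\eta$ for which $|p+\eta|\le1$ and, when $x\in D$, also $\langle p+\eta,E\rangle\ge\cos\theta$. It carries $r$-dimensional measure. For $r=0$ it is a single point of mass one.

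For $Z=\Sigma$ and $Z=\partial\Sigma$ we need a second parameter set $Q_x$. Let $p^Z$ be the projection of $p$ to $T_xZ$ and let $\rho=|p^Z|$. Where $\rho>0$, let $L_x$ be the orthogonal complement of $p^Z$ in $T_xZ$. It has dimension $n-r$.

* For $Z=\Sigma$, let $Q_x=\{b:0\le b\le1\}$ and
$$
w=\sqrt{1-b^2\rho^2},\qquad y=b\,p^Z+w\nu,\qquad \alpha=w-b\langle p,\nu\rangle .
$$

* For $Z=\partial\Sigma$, let
$$
w=\sqrt{1-b^2\rho^2-t^2},\qquad y=b\,p^Z+t\mu+w\nu,
$$
$$
\alpha=w-b\langle p,\nu\rangle+\big(t-b\langle p,\mu\rangle\big)\cot\theta,
$$
and
$$
Q_x=\{(b,t):\ 0\le b\le1,\ \ t\ge b\langle p,\mu\rangle,\ \ w\cos\theta-t\sin\theta\ge\cos\theta\}.
$$

By (2.1), in both cases $y$ is a unit vector of the form

$$
y=bp+\alpha\nu-\gamma E,\qquad\gamma\ge0. \tag{3.1}
$$

The last condition defining $Q_x$ on $\partial\Sigma$ says that $y\in W$. Let $o$ denote the point $b=1$ in the first case, and the point $(1,\langle p,\mu\rangle)$ in the second.

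**Lemma 3.1.** *The set $Q_x$ is convex and contains $o$. The function $\alpha$ is concave and nonnegative on it. The function $w$ is positive, and it is nondecreasing along each segment of $Q_x$ starting at $o$. For $Z=\partial\Sigma$, the set $Q_x$ contains $(b,b\langle p,\mu\rangle)$ for every $b\in[0,1]$.*

*Proof.* Let $Z=\Sigma$. Since $|bp+(1-b)\nu|\le1$, we have $\alpha\ge1-b$. The other claims are clear.

Let $Z=\partial\Sigma$. At $t=b\langle p,\mu\rangle$ the vector $y$ agrees with the one defined for $Z=\Sigma$. Hence

$$
\langle y,E\rangle=b\langle p,E\rangle+\alpha\cos\theta\ge b\cos\theta+(1-b)\cos\theta=\cos\theta .
$$

This proves the last claim, and in particular $o\in Q_x$. The set $Q_x$ is convex and $\alpha$ is concave, because $w$ is concave and $\cos\theta\ge0$.

Since $w\le1$, the last defining inequality forces $t\le0$. Thus $\langle p,\mu\rangle\le b\langle p,\mu\rangle\le t\le0$ on $Q_x$. It follows that $w\ge\sqrt{1-b^2|p^\Sigma|^2}>b|\langle p,\nu\rangle|$, so $w>0$ and $\alpha\ge0$. Along a segment starting at $o$, both $b$ and $|t|$ are nonincreasing, so $w$ is nondecreasing. ∎

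**Proposition 3.2.** *As polynomials in $z$,*

$$
\begin{aligned}
\sum_{j=0}^N\binom Nj\mathcal V_jz^j={}&\sum_{Z}z^r\int_Z\int_{F_x}\det\big(I+z(B+\alpha h)|_{T_xZ}\big)\\
&+\sum_{Z=\Sigma,\ \partial\Sigma}z^r\int_Z\rho^2\int_{Q_x}\frac bw\,\det\big(I+z(bB+\alpha h)|_{L_x}\big).
\end{aligned} \tag{3.2}
$$

*Proof.* Define $\Phi(x,y)=x+z(y-\cos\theta\,E)$ on $\mathbb R^N\times\mathbb R^N$, and put

$$
\lambda=(-1)^n\,\Phi_N\,d\Phi_1\wedge\dots\wedge d\Phi_n .
$$

Then $d\lambda$ is the pullback of the volume form by $\Phi$. The form $\lambda$ vanishes on the set $\mathcal F=\{x_N=0,\ y_N=\cos\theta\}$, and so does the restriction of $d\lambda$.

For fixed $b\in[0,1]$, let $S_b$ be the set of pairs $(x,y)$ given by the formulas above, with $x\in\Sigma$ or $x\in\partial\Sigma$. It consists of a graph over $\Sigma$ and a family of circular arcs over $\partial\Sigma$. By Lemma 3.1, each arc joins the graph to $\mathcal F$. Thus $S_b$ is a piecewise smooth $n$-chain with boundary in $\mathcal F$, and it depends smoothly on $b$.

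For $b=0$ the arcs are points and $S_0$ is the graph of $\nu$. By (2.2), $\int_{S_0}\lambda$ is the left side of (3.2). We compute $\int_{S_1}\lambda$ and then the change from $b=1$ to $b=0$.

*Step 1.* Consider

$$
\Lambda=\{(x,p(x)+\eta):\ x\in\overline\Omega,\ \eta\in F_x\}.
$$

Orient its piece over each stratum by the splitting $T_xZ\oplus(T_xZ)^\perp=\mathbb R^N$. The four pieces fit together with cancelling common faces, exactly as the pieces $\{x+\varepsilon\eta\}$ of a tubular neighbourhood of $\overline\Omega$ do. Over $D$ the segment $p+F_x$ ends on the flat face of $W$, because $\cos\theta\ge0$. Hence $\partial\Lambda$ is $S_1$ plus a chain in $\mathcal F$.

In the $\eta$ directions, $d\Phi$ is $z$ times the identity. For $v,v'\in T_xZ$ we have

$$
\langle d\Phi(v),v'\rangle=\langle v,v'\rangle+z(B+\alpha h)(v,v').
$$

By Stokes' theorem, $\int_{S_1}\lambda=\int_\Lambda d\lambda$ equals the first sum in (3.2).

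*Step 2.* By Stokes' theorem again, $\int_{S_0}\lambda-\int_{S_1}\lambda$ is the integral of $d\lambda$ over the chain swept out by $S_b$ as $b$ decreases. We compute this Jacobian. It vanishes where $\rho=0$, so assume $\rho>0$ and put $e=p^Z/\rho$. Write

$$
y=b\rho\,e+\tau\omega,\qquad\tau=\sqrt{1-b^2\rho^2},
$$

where $\omega$ is a unit normal to $Z$. For $r=1$ we have $\omega=\nu$. For $r=2$ we have $\omega=\cos\varphi\,\nu+\sin\varphi\,\mu$, and we use $\varphi$ as a coordinate. In both cases $\omega$ is the outward direction that orients $S_b$.

Put $\hat e=\tau e-b\rho\,\omega$. Complete an orthonormal basis of $L_x$ to one of $\mathbb R^N$ by adding $y$, $\hat e$ and, if $r=2$, $\partial_\varphi\omega$. Then

$$
\partial_b\Phi=\frac{z\rho}\tau\,\hat e,\qquad\partial_\varphi\Phi=z\tau\,\partial_\varphi\omega .
$$

Since $|y|=1$, for $v\in T_xZ$ we have

$$
\langle d\Phi(v),y\rangle=\langle v,y\rangle=b\rho\langle v,e\rangle .
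$$

By (3.1), for $v,v'\in L_x$ we have

$$
\langle d\Phi(v),v'\rangle=\langle v,v'\rangle+z(bB+\alpha h)(v,v').
$$

The Jacobian matrix is therefore block triangular, with determinant

$$
\pm\, z^r\,b\rho^2\,\tau^{r-2}\det\big(I+z(bB+\alpha h)|_{L_x}\big).
$$

The sign is $+$, because the lowest order term in $z$ is $z^r\tau^{r-1}\langle-\partial_by,\omega\rangle=z^rb\rho^2\tau^{r-2}$. Finally, $\tau=w$ when $r=1$, and $d\varphi=dt/w$ when $r=2$. This gives the second sum in (3.2). ∎

**Corollary 3.3.** *If $\Sigma$ is $k$-admissible and $U$ is also convex, then*

$$
\int_\Omega H_{k+1}(D^2U)\,dx\le\mathcal V_{k+1}. \tag{3.3}
$$

*Proof.* Compare the coefficients of $z^{k+1}$ in (3.2). The stratum $\Omega$ contributes $\int_\Omega\sigma_{k+1}(B)$. Every other integrand is a nonnegative weight times $\sigma_{k+1-r}$ of a restriction of $B+\alpha h$ or of $bB+\alpha h$.

On $T\Sigma$, on $T\partial\Sigma$, and on $L_x$ for $r=1$, the form $h$ lies in $\overline\Gamma_k$. On $L_x$ for $r=2$, it lies in $\overline\Gamma_{k-1}$. Since $B\ge0$ and $\alpha\ge0$, all these integrands are nonnegative. ∎

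In particular, $\mathcal V_{k+1}>0$.

## 4. Construction of a subsolution

In this section $\Omega$ is any bounded open set. The second boundary value problem for Hessian quotient equations was solved on uniformly convex domains by Urbas [18]. We need only a subsolution, and Perron's method provides one without any convexity of $\Omega$.

**Proposition 4.1.** *Let $1\le j\le n$. Suppose there is a constant $0<C<|W|$ such that*

$$
\int_\Omega H_j(D^2V)\,dx\le C
$$

*for every smooth convex function $V$ on $\mathbb R^N$ with $DV\in\operatorname{int}W$. Then for each compact set $K\subset\Omega$ there is a smooth function $U$ near $K$ with*

$$
DU\in\operatorname{int}W,\qquad D^2U>0,\qquad \det D^2U\ge H_j(D^2U).
$$

*Proof.* For positive definite $X$, put

$$
G(X)=\Big(\frac{\det X}{H_j(X)}\Big)^{\frac1{N-j}}=H_{N-j}(X^{-1})^{-\frac1{N-j}} .
$$

Extend $G$ by zero to singular $X\ge0$. It is continuous, increasing, homogeneous of degree one and concave (see [12]), and $G\le H_1$. Hence $G(X)=\inf_{M\in\mathcal M}\operatorname{tr}(MX)$ for a countable family $\mathcal M$ of positive semidefinite matrices.

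Fix an open set $O$ with $K\subset O\Subset\Omega$, and a number $\delta>0$. Let $\mathcal S$ be the class of convex functions $U$ on $\mathbb R^N$ whose subgradients lie in $W$ and which satisfy

$$
G(D^2U)\ge e^{\delta U}\quad\text{a.e. in }O. \tag{4.1}
$$

Here $D^2U$ is the Alexandrov Hessian. The singular part of the distributional Hessian of a convex function is nonnegative. So (4.1) is equivalent to the family of distributional inequalities $\operatorname{tr}(MD^2U)\ge e^{\delta U}$, $M\in\mathcal M$.

*Step 1: the maximal subsolution.* The class $\mathcal S$ contains $\langle y_0,x\rangle+c\sqrt{1+|x|^2}-c'$ for $y_0\in\operatorname{int}W$, small $c>0$ and large $c'$. It is closed under maxima by the pointwise form of (4.1), and under locally uniform limits by the distributional form.

Its members are $1$-Lipschitz, and $\int\phi\,e^{\delta U}\le\frac1N\int|D\phi|$ for nonnegative $\phi\in C^\infty_c(O)$. So they are locally uniformly bounded above. Therefore the supremum $U$ of $\mathcal S$ belongs to $\mathcal S$.

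Define the convex function

$$
\psi(y)=\max_{x\in\overline O}\big(\langle x,y\rangle-U(x)\big),\qquad y\in\mathbb R^N .
$$

For $y\in W$, the function $\max\{U,\langle\cdot,y\rangle-\psi(y)\}$ equals $U$ on $O$, so it belongs to $\mathcal S$. By maximality,

$$
U(x)\ge\langle x,y\rangle-\psi(y)\qquad\text{for all }x\in\mathbb R^N,\ y\in W. \tag{4.2}
$$

*Step 2: the reverse inequality for $\psi$.* Let $y_0\in\operatorname{int}W$ be a point where $\psi$ is twice differentiable. Put $x_0=D\psi(y_0)$ and $Y=D^2\psi(y_0)$. Then $x_0\in\overline O$, and equality holds in (4.2) at $(x_0,y_0)$. We claim that

$$
H_{N-j}(Y)\ge e^{-(N-j)\delta U(x_0)}. \tag{4.3}
$$

Suppose not. Then $X=(Y+2\varepsilon I)^{-1}$ satisfies $G(X)>e^{\delta U(x_0)}$ for some $\varepsilon>0$. Apply (4.2) with $y=y_0+(Y+\varepsilon I)^{-1}(x-x_0)$ and use the second order expansion of $\psi$. For $x\ne x_0$ near $x_0$ this gives

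$$
U(x)>\phi(x):=U(x_0)+\langle y_0,x-x_0\rangle+\tfrac12\langle X(x-x_0),x-x_0\rangle .
$$

Take a small ball about $x_0$ and then a small $\varepsilon'>0$. On this ball, $D\phi\in W$ and $G(X)>e^{\delta(\phi+\varepsilon')}$. Near its boundary, $\phi+\varepsilon'<U$. Replacing $U$ by $\max\{U,\phi+\varepsilon'\}$ in the ball gives a member of $\mathcal S$ that exceeds $U$ at $x_0$. This contradiction proves (4.3).

*Step 3: integration.* This step is a one-sided form of the Legendre duality of Hessian measures [4]. On $\operatorname{int}W$, let $\psi_\varepsilon$ be the standard mollification of $\psi$ at scale $\varepsilon$ plus the function

$$
-\varepsilon\log(1-|y|^2)-\varepsilon\log(y_N-\cos\theta).
$$

Then $D\psi_\varepsilon:\operatorname{int}W\to\mathbb R^N$ is a diffeomorphism. The Legendre transform $V_\varepsilon$ of $\psi_\varepsilon$ is smooth and convex, with $DV_\varepsilon\in\operatorname{int}W$.

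Almost everywhere, $D^2\psi_\varepsilon\to D^2\psi$ and $D\psi_\varepsilon\to D\psi\in\overline O\subset\Omega$. We use Fatou's lemma, the substitution $x=D\psi_\varepsilon(y)$, and the identity $H_{N-j}(X^{-1})\det X=H_j(X)$. They give

$$
\int_WH_{N-j}(D^2\psi)\,dy\le\liminf_{\varepsilon\to0}\int_\Omega H_j(D^2V_\varepsilon)\,dx\le C .
$$

Together with (4.3), this yields

$$
\delta\max_{\overline O}U\ge\frac1{N-j}\log\frac{|W|}C>0 .
$$

The oscillation of $U$ on $O$ is at most $\operatorname{diam}\Omega$. So for small $\delta$ we have $U\ge0$ on $O$, and then $\operatorname{tr}(MD^2U)\ge1$ in $O$ for all $M\in\mathcal M$.

A mollification of $U$ therefore satisfies $G(D^2U)\ge1$ near $K$, and in particular $D^2U>0$ there. Its gradient map is then open and takes values in $W$, so it takes values in $\operatorname{int}W$. ∎

## 5. Comparison of consecutive quermassintegrals

The next lemma gives a lower bound for the mixed terms in (3.2) that is uniform in $h$.

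**Lemma 5.1.** *Assume (1.3). Let $B$ be a positive definite form on $\mathbb R^N$ with $\det B\ge H_{k+1}(B)$. Let $r\in\{1,2\}$, let $L\subset\mathbb R^N$ be a subspace of dimension $n-r$, and let $A\in\overline\Gamma_{k+1-r}$ be a form on $L$. Put*

$$
P_i=\partial_A^{\,i}\sigma_{k+1-r},\qquad q=k+1-r-i .
$$

*If $q\ge1$, then at $B|_L$*

$$
\frac{(k+1)(q+1)}{k+2}\,P_i\ \ge\ \frac{n+1-k}{n-k}\,\partial_IP_i\ \ge\ 0. \tag{5.1}
$$

*Proof.* By continuity we may assume $A\in\Gamma_{k+1-r}$. Then $P_i$ is hyperbolic of degree $q$, and its cone contains $\Gamma_{k+1-r}$.

Fix $J$ with $k+2\le J\le N$, and put $R=R_J(B)$. Since $L$ has codimension $r+1$, Lemma 2.1(b) gives $R_{J-r-1}(B|_L)\ge R$. Apply Lemma 2.1(c) successively $J-k-2$ times. We obtain

$$
X=B|_L-(J-k-2)R\,I\in\Gamma_{k+1-r},\qquad R_{k+1-r}(X)\ge R .
$$

By Lemma 2.1(b), $R_{P_i}(X)\ge R$. By Lemma 2.1(a),

$$
q\,R_{P_i}(B|_L)\ \ge\ (q+J-k-2)\,R=\frac{q+J-k-2}J\cdot\frac{H_J(B)}{H_{J-1}(B)} .
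$$

Multiply these inequalities over the $m=n-k$ values of $J$. The quotients telescope to $\det B/H_{k+1}(B)\ge1$. Hence

$$
\big(q\,R_{P_i}(B|_L)\big)^m\ \ge\ \prod_{J=k+2}^{N}\frac{q+J-k-2}J=\prod_{s=q}^{k+1}\Big(1+\frac ms\Big)^{-1}. \tag{5.2}
$$

The function $s\mapsto(s+1)^2\big(1+2\log(1+m/s)\big)$ is increasing for $s\ge1$. By (1.3) it is at most $m$ at $s=k$. So for $1\le s\le k$,

$$
\Big(\frac{(s+1)^2}{s(s+2)}\Big)^m\ge\exp\frac m{(s+1)^2}\ge e\Big(1+\frac ms\Big)^2 .
$$

Multiplying over $s=q,\dots,k$ gives

$$
\Big(\frac{(q+1)(k+1)}{q(k+2)}\Big)^m\ \ge\ \Big(1+\frac1m\Big)^m\prod_{s=q}^{k+1}\Big(1+\frac ms\Big). \tag{5.3}
$$

The product of (5.2) and (5.3) is the $m$th power of the first inequality in (5.1), after division by $\partial_IP_i>0$. ∎

**Proposition 5.2.** *Assume (1.3), and let $\Sigma$ be $k$-admissible. Suppose there is a smooth function $U$ near $\overline\Omega$ with $DU\in\operatorname{int}W$, $D^2U>0$ and $\det D^2U\ge H_{k+1}(D^2U)$. Then $\mathcal V_{k+1}\ge\mathcal V_k$.*

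*Proof.* We have $(k+1)\binom N{k+1}=(N-k)\binom Nk$. So it suffices to show that, in each term on the right of (3.2), the coefficients $c_j$ of $z^j$ satisfy

$$
(k+1)\,c_{k+1}\ge(N-k)\,c_k. \tag{5.4}
$$

If $k+1-r=0$, then $c_k=0$ and there is nothing to prove. Assume from now on that $k+1-r\ge1$.

*The first sum.* By Newton's inequalities and $\det B\ge H_{k+1}(B)$, we have $H_{k+1}(B)\ge H_k(B)$. That is, $R_{k+1}(B)\ge1/(k+1)$. By Lemma 2.1(a) and (b),

$$
R_{k+1-r}\big((B+\alpha h)|_{T_xZ}\big)\ge R_{k+1-r}(B|_{T_xZ})\ge R_{k+1}(B)\ge\frac1{k+1}.
$$

In dimension $N-r$ we have $\partial_I\sigma_{k+1-r}=(N-k)\sigma_{k-r}$. So (5.4) holds pointwise for these integrands.

*The second sum.* Fix $x\in Z$ with $\rho>0$. Define $P_i$ and $q$ as in Lemma 5.1, with $L=L_x$ and $A=h|_{L_x}$. On $L_x$ we have $\partial_I\sigma_{k+1-r}=(n-k)\sigma_{k-r}$. Taylor's formula gives

$$
\sigma_{k+1-r}(bB+\alpha h)=\sum_i\frac{\alpha^ib^q}{i!}P_i(B),
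$$

$$
\sigma_{k-r}(bB+\alpha h)=\frac1{n-k}\sum_{i:\,q\ge1}\frac{\alpha^ib^{q-1}}{i!}\,\partial_IP_i(B).
$$

The term with $q=0$ occurs only in the first expansion. It equals $\alpha^{k+1-r}\sigma_{k+1-r}(A)$, which is nonnegative by admissibility. In view of (5.1), it remains to prove that for $q\ge1$,

$$
\int_{Q_x}\frac{b^{q+1}\alpha^i}w\ \ge\ \frac{q+1}{k+2}\int_{Q_x}\frac{b^{q}\alpha^i}w. \tag{5.5}
$$

Put $b=1-s$. If $r=2$, also put $t=\langle p,\mu\rangle+s\zeta$, so that the area element is $s\,ds\,d\zeta$, and fix $\zeta$. By Lemma 3.1, $s$ then ranges over an interval starting at $0$. On this interval, $\alpha/s$ and $1/w$ are nonincreasing.

Since $i+r-1=k-q$, we can write

$$
\frac{\alpha^i}w\,s^{r-1}=s^{k-q}g(s),
$$

where $g\ge0$ is nonincreasing on $(0,1)$ after extension by zero. The function $1-s-\frac{q+1}{k+2}$ has mean zero for the weight $(1-s)^qs^{k-q}$. It changes sign once, from positive to negative. Therefore

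$$
\int_0^1\Big(1-s-\frac{q+1}{k+2}\Big)(1-s)^qs^{k-q}g(s)\,ds\ge0 .
$$

This is (5.5) when $r=1$. When $r=2$, integrate it in $\zeta$. ∎

## 6. Proof of Theorem 1.1 and Theorem 1.2

### 6.1. The inequalities

Let $\Sigma$ be $k$-admissible, and suppose first that $\mathcal V_{k+1}(\Omega)<|W|$. By Corollary 3.3, Proposition 4.1 applies with $j=k+1$ and $C=\mathcal V_{k+1}(\Omega)$.

For small $\varepsilon>0$, consider the inner parallel hypersurface $\Sigma_{-\varepsilon}$ of §2.1. It is $\theta$-capillary. It is also $k$-admissible, because $h(I-\varepsilon h)^{-1}\ge h$. A sufficiently small upward translate of $\overline\Omega_{-\varepsilon}$ is a compact subset of $\Omega$. Apply Proposition 4.1 to this compact set and translate back. We obtain a smooth $U$ near $\overline\Omega_{-\varepsilon}$ with

$$
DU\in\operatorname{int}W,\qquad D^2U>0,\qquad\det D^2U\ge H_{k+1}(D^2U).
$$

By Maclaurin's inequality,

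$$
H_{k+1}(D^2U)\ge(\det D^2U)^{\frac{k+1}N}\ge H_{k+1}(D^2U)^{\frac{k+1}N},
$$

so $H_{k+1}(D^2U)\ge1$. Corollary 3.3 then gives $\mathcal V_{k+1}(\Omega_{-\varepsilon})\ge\mathcal V_0(\Omega_{-\varepsilon})$. If (1.3) holds, Proposition 5.2 gives $\mathcal V_{k+1}(\Omega_{-\varepsilon})\ge\mathcal V_k(\Omega_{-\varepsilon})$. Letting $\varepsilon\to0$, we conclude that

$$
\mathcal V_{k+1}<|W|\quad\Longrightarrow\quad\mathcal V_0\le\mathcal V_{k+1},\quad\text{and, under (1.3),}\quad\mathcal V_k\le\mathcal V_{k+1}. \tag{6.1}
$$

Now let $\Sigma$ be an arbitrary $k$-admissible capillary hypersurface. Since $\mathcal V_{k+1}>0$ and $k+1\le n$, we may dilate it so that $\mathcal V_{k+1}=|W|$. Apply (6.1) to slightly smaller dilates and pass to the limit. We get $\mathcal V_0\le|W|$, and also $\mathcal V_k\le|W|$ under (1.3). By homogeneity, this is (1.2) for the pairs $(k+1,0)$ and $(k+1,k)$.

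A $k$-admissible hypersurface is $i$-admissible for $1\le i\le k$. Condition (1.3) also persists when $k$ is replaced by $i$. Indeed, it forces $n\ge5k$, and $(i+1)^2(1+2\log(n/i))$ is increasing for $1\le i\le n/2$.

Thus (1.2) holds for every consecutive pair $(i+1,i)$ with $1\le i\le k$. The pair $(1,0)$ is the relative isoperimetric inequality. Chaining these proves all the inequalities of Theorem 1.1.

### 6.2. The equality cases

We adapt the argument of Guan and Li [7]. Let $\Sigma^+$ be the open set of interior points of $\Sigma$ where $h\in\Gamma_{k+1}$.

This set meets every component of $\Sigma$. To see this, maximize the distance from $-TE$ on the component, with $T$ large. The maximum is attained at an interior point, and $h$ is definite there. Since $H_1\ge0$, it is positive definite.

Small variations supported in $\Sigma^+$ preserve admissibility. Hence a hypersurface attaining equality is stationary for the deficit under such variations.

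*The pair $(k+1,k)$.* Suppose equality holds, and normalize so that $\mathcal V_{k+1}=\mathcal V_k=|W|$. By (2.3), $H_{k+1}=H_k$ on $\Sigma^+$. Newton's inequalities then give $H_i\ge1$ on $\Sigma^+$ for all $i\le k+1$. So $\Sigma^+$ is closed in the interior of $\Sigma$, and therefore equals that interior.

It follows that $H_k\ge H_{k-1}$ on $\Sigma$. On the other hand, by (1.1),

$$
\int_\Sigma(H_k-H_{k-1})\big(1-\cos\theta\langle\nu,E\rangle\big)\,dA=0 .
$$

Hence $H_{k+1}=H_k=H_{k-1}$, and $h=I$ everywhere. Each component of $\Sigma$ is then a unit spherical cap or a unit sphere. A cap contributes $|W|$ to $\mathcal V_k$, and a sphere contributes more. Since $\mathcal V_k=|W|$, the hypersurface is a single cap.

Equality for a pair $(j,\ell)$ in Theorem 1.1 forces equality for all the consecutive pairs between them. If $j\ge2$, the preceding argument applies with $j-1$ in place of $k$. If $j=1$, we use the equality case of the relative isoperimetric inequality. This completes the proof of Theorem 1.1.

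*The pair $(k+1,0)$ in arbitrary dimension.* Suppose equality holds in Theorem 1.2, and normalize so that $\mathcal V_{k+1}=\mathcal V_0=|W|$. By (2.3), $H_{k+1}=1$ on $\Sigma^+$. Maclaurin's inequalities give $H_i\ge1$ there for $i\le k+1$. As before, $\Sigma^+$ is the whole interior.

Then $H_k\ge1$, and (1.1) gives $\mathcal V_1\le\mathcal V_{k+1}=|W|$. Since $\mathcal V_0=|W|$, equality holds in the relative isoperimetric inequality. So $\Sigma$ is a spherical cap. This completes the proof of Theorem 1.2. ∎

### 6.3. Proof of Corollary 1.3

The hypothesis says that $T_1=HI-h\ge0$, and (1.3) holds for $k=1$ when $n\ge33$. The divergence theorem gives

$$
\int_\Sigma\langle\nu,E\rangle\,dA=|D|,\qquad\int_\Sigma H\langle\nu,E\rangle\,dA=\sin\theta\,|\partial\Sigma| .
$$

Substituting these in (1.1) turns the case $(j,\ell)=(2,1)$ of Theorem 1.1 into the stated inequality. ∎
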